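\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,mathrsfs,enumitem}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\rm(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shI}{\mathscr{I}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\shV}{\mathscr{V}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\divisor}{\operatorname{div}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\quadand}{\quad\text{and}\quad}

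\title{Optimal Miyaoka--Yau inequalities in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, we determine the smallest constant $\mu_p$ such that $K^2\leq\mu_p\chi$ holds for all minimal surfaces of general type in characteristic $p$. For $p\geq 5$ it is the ratio attained by Raynaud's surfaces, which proves a conjecture of Gu. In characteristic three it is $22$. The proof rests on a replacement for Arakelov's positivity theorem that holds for fibrations whose generic fiber is regular but not smooth. This also gives a lower bound for $K^2$ in terms of the genera of base and fiber, and twisted forms of the curves $X_{p,1}$ of Hilario and Schr\"oer occur as generic fibers of extremal fibrations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{Introduction}

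Fix an algebraically closed field $k$ of characteristic $p>0$. In this paper we determine the correct form over $k$ of the \emph{Bogomolov--Miyaoka--Yau inequality}
\begin{equation}\label{BMY}
K_S^2\leq 9\chi(\O_S),
\end{equation}
which holds for minimal surfaces of general type over the complex numbers (see \cite{Miyaoka,Yau}).

The inequality \eqref{BMY} fails over $k$, and even the Euler number $c_2(S)=12\chi(\O_S)-K_S^2$ can be negative. This happens for the surfaces with which Raynaud \cite{Raynaud} disproved Kodaira vanishing. Shepherd-Barron \cite{SB} showed that every minimal surface of general type with $c_2(S)<0$ is fibered in singular rational curves. The generic fiber is then a regular twisted form of a rational cuspidal curve, just as for the \emph{quasielliptic fibrations} of Bombieri and Mumford \cite{BM}, but of higher genus. Our starting point is the work of Hilario and Schr\"oer \cite{HS}. They constructed a hierarchy $X_{p,n}$ of rational cuspidal curves that admit regular twisted forms, and they expect these forms to play the role for surfaces of general type that quasielliptic curves play for surfaces of special type. We study the numerical side of this circle of ideas: how far from characteristic zero can a surface be pushed by cuspidal fibers, and which fibers are extremal?

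Gu \cite{Gu} asked for the best constant in \eqref{BMY} in each characteristic. He found it for $p=5$ and conjectured that Raynaud's surfaces are extremal for all $p\geq 5$ (see \cite[Conjecture~1.4]{Gu}). Gu, Sun and Zhou \cite{GSZ} proved $K_S^2\leq 32\chi(\O_S)$ for all $p$, analyzed the case of equality, and verified the conjecture for surfaces with hyperelliptic Albanese fibration. Our first main result answers Gu's question for all primes and proves the conjecture. Put
$$
\mu_2=32,\qquad \mu_3=22,\qquad \mu_p=\frac{4(3p+1)(p-3)}{p^2-4p-1}\quad(p\geq 5).
$$

\begin{maintheorem}[See Theorems~\ref{main} and~\ref{sharp}]
Every minimal surface $S$ of general type over $k$ satisfies
$$
K_S^2\leq\mu_p\,\chi(\O_S),
$$
and equality holds for surfaces with arbitrarily large $K_S^2$.
\end{maintheorem}

The new cases are $p=3$ and $p\geq 7$. For comparison, we have $\mu_p=12+16/p+O(p^{-2})$, while the estimates in \cite{GSZ} give $12+40/p+O(p^{-2})$. For $p\neq 3$, we also characterize the extremal surfaces. They are those with a fibration, over a curve of genus at least two, whose geometric fibers are all integral and rational with a single singularity, a cusp with the multiplicity sequence of $y^2=x^{\max(p,5)}$. Characteristic three does not follow this pattern. Here we construct a surface with $K_S^2=22$ and $\chi(\O_S)=1$ whose general fiber has two cusps.

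The main obstacle is that the relative canonical class $K_{S/C}=K_S-f^*K_C$ of a relatively minimal fibration $f\colon S\ra C$ need not be nef. For smooth generic fiber it is nef, by theorems of Arakelov \cite{Arakelov} and Szpiro \cite{Szpiro}. We show that in general the failure is bounded by a local invariant. Each singularity of the geometric generic fiber is a plane cusp, with a multiplicity $e$ and a first characteristic exponent $\beta$. Let $\tau$ be the minimum of the numbers $1/e+1/\beta$, with $\tau=1$ if there are no singularities. Over the complex numbers, this expression is the \emph{log canonical threshold}.

\begin{maintheorem}[See Theorem~\ref{positivity}]
Let $f\colon S\ra C$ be a relatively minimal fibration with fibers of arithmetic genus $g\geq 2$, over a curve of genus $b\geq 2$. Then $K_S-\tau f^*K_C$ is nef, and
$$
K_{S/C}^2\geq-\frac{2g}{2g-1}\,(1-\tau)(2g-2)(2b-2).
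$$
\end{maintheorem}

The proof has two ingredients. Along the curves swept out by the cusps, we blow up the graph of $f$ repeatedly and compare degrees of tangent cones. This is an elementary substitute for subadjunction in the sense of Kawamata \cite{Kawamata}. We then pass to a resolution of a base-change of $S$. In the critical case this is a ruled surface, on which the canonical class can be expressed through any given divisor of fiber degree one. In contrast to \cite{GSZ}, no Harder--Narasimhan filtrations are used.

In characteristic zero, Arakelov's theorem yields $K_S^2\geq 8(g-1)(b-1)$ (see \cite{Beauville}). Our third main result says that in characteristic $p$, asymptotically exactly half of this survives.

\begin{maintheorem}[See Theorems~\ref{Arakelov bound} and~\ref{sharp}]
For $f\colon S\ra C$ as above, define the real number $d>3$ by $(d-1)(d-2)=2g$. Then
$$
K_S^2\geq 4\left(1+\frac{2}{d}\right)(g-1)(b-1).
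$$
For given $g$, equality occurs for some fibration if and only if $d$ or $d-1$ is a power of $p$.
\end{maintheorem}

For $d=p\geq 5$, equality is attained by a fibration whose generic fiber is a twisted form of
$$
X_{p,1}=\Spec K[T^{p-1},T^p]\cup\Spec K[T^{-1}],\qquad K=k(C).
$$
In this sense the expectation of \cite{HS} is borne out by the first layer of their hierarchy. Among the $X_{p,n}$ with $n\geq 2$, only the cuspidal cubic $X_{2,2}$ can be the geometric generic fiber of a smooth surface, because the others have embedding dimension at least three (see \cite[Section~6]{HS}).

\medskip
Here is the plan of the paper. Section~\ref{Cusps} collects facts on the singularities of geometric generic fibers. In Section~\ref{Curves of cusps} we bound the degree of $K_S$ on the curves of cusps, and Section~\ref{Ruled} contains the computation on ruled surfaces. The two are combined in Section~\ref{Positivity}. Section~\ref{Genus two} supplies a further inequality for fibrations of genus two, which is needed in characteristic three. We prove the Miyaoka--Yau inequality in Section~\ref{MY} and construct extremal surfaces in Section~\ref{Extremal}.

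\section{Cusps on generic fibers}\label{Cusps}

We begin with local facts on plane curves, for which \cite{Campillo} is a reference in arbitrary characteristic. Let $F$ be a curve on a smooth surface over an algebraically closed field. A \emph{cusp} is a singular point $x\in F$ at which $F$ is reduced and unibranch. Put $F_0=F$ and $x_0=x$. Blowing up $x_{i-1}$ produces an exceptional curve $E_i$ and a strict transform $F_i$, which meet in a single point $x_i$. Let $m_i$ be the multiplicity of $F_i$ at $x_i$. The tangent cone at $x_i$ is an $m_i$-fold line, called the \emph{tangent line} of $F_i$. Since $(F_i\cdot E_i)=m_{i-1}$, we have $m_i\leq m_{i-1}$, and
\begin{equation}\label{transversality}
m_i=m_{i-1}\quad\Longleftrightarrow\quad\text{$F_i$ and $E_i$ have different tangent lines at $x_i$.}
\end{equation}
The contribution $\delta$ of the cusp to the arithmetic genus is given by $2\delta=\sum m_i(m_i-1)$.

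\begin{definition}
Put $e=m_0$, let $n\geq 1$ be the first index with $m_n<e$, and put $\beta=ne+m_n$. We call $(e,\beta)$ the \emph{type} of the cusp and $\tau(x)=1/e+1/\beta$ its \emph{threshold}.
\end{definition}

For example, $y^e=x^\beta$ has type $(e,\beta)$ whenever $2\leq e<\beta$ are relatively prime. Note that $m_n=1$ is equivalent to $\beta\equiv 1$ modulo $e$.

\begin{lemma}\label{local facts}
For a cusp $x\in F$ of type $(e,\beta)$, the following hold:
\begin{enumerate}
\item Each smooth curve $\Gamma$ through $x$ has $(F\cdot\Gamma)_x\in\{e,2e,\ldots,ne,\beta\}$.
\item We have $2\delta\geq(e-1)(\beta-1)$, with equality if $\beta\equiv 1$ modulo $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Noether's formula, $(F\cdot\Gamma)_x=m_0+\ldots+m_j$, where $x_j$ is the last of our points that lies on a strict transform of $\Gamma$. These strict transforms are transversal to the exceptional curves, whereas $F_n$ is tangent to $E_n$ by \eqref{transversality}. Hence $j\leq n$.

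(ii) We have $2\delta=ne(e-1)+2\delta'$, where $\delta'$ refers to $x_n\in F_n$. So the claim is $2\delta'\geq(m_n-1)(e-1)$. For $m_n=1$ both sides vanish. Otherwise $x_n$ is a cusp of some type $(m_n,\beta')$, and $e=(F_n\cdot E_n)\leq\beta'$ by (i). Induction on the multiplicity finishes the proof.
\end{proof}

By a \emph{fibration} we mean a morphism $f\colon S\ra C$ from a smooth projective connected surface over $k$ onto a smooth curve, with $f_*\O_S=\O_C$. It is \emph{relatively minimal} if no fiber contains a $(-1)$-curve. We always write $g$ for the arithmetic genus of the fibers and $b$ for the genus of $C$, and abbreviate
$$
\gamma=2g-2\quadand w=2b-2.
$$
Thus $K_S\cdot f^*K_C=\gamma w$ and $K_S^2=K_{S/C}^2+2\gamma w$. The symbol $\equiv$ between divisors denotes numerical equivalence.

Let $\Omega$ be an algebraic closure of $k(C)$. The geometric generic fiber $F=S\times_C\Spec\Omega$ is a curve on the smooth surface $S_\Omega=S\otimes_k\Omega$. It is integral by \cite[Corollary~7.3]{Badescu}, and unibranch because the generic fiber is regular. So all its singular points are cusps. We define the \emph{threshold} $\tau$ of the fibration as the minimum of their thresholds, with $\tau=1$ if $F$ is smooth. For each cusp $x\in F$, the closure of its image in $S$ is a horizontal integral curve $\Gamma_x$, called a \emph{curve of cusps}.

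\begin{lemma}\label{p-power}
If $x\in F$ is a cusp of type $(e,\beta)$, then $e$ or $\beta$ is a power of $p$.
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_x$. The curve $\Gamma_\Omega\subset S_\Omega$ is smooth at $x$, since $x$ lies over the generic point of $\Gamma$. Its intersection with $F$ is the spectrum of $k(\Gamma)\otimes_{k(C)}\Omega$. So $(F\cdot\Gamma_\Omega)_x$ is the inseparable degree of $k(C)\subset k(\Gamma)$, and Lemma~\ref{local facts}(i) applies.
\end{proof}

The threshold is bounded below in terms of the genus.

\begin{lemma}\label{threshold bound}
Suppose $g\geq 2$, and define $d>3$ by $(d-1)(d-2)=2g$. Then
$$
1-\tau\leq\frac{2g-1}{d(d-1)}.
$$
Equality holds if and only if $F$ has a cusp of type $(d-1,d)$.
\end{lemma}

\begin{proof}
Consider a cusp of type $(e,\beta)$, and put $u=e-1$ and $v=2g/u$. Lemma~\ref{local facts}(ii) gives $\beta-1\leq v$. In particular $u(u+1)\leq 2g$, so $u\leq d-2$. Now
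$$
1-\frac1e-\frac1\beta\leq 1-\frac{1}{u+1}-\frac{1}{v+1}=\frac{2g-1}{2g+1+u+v}.
$$
The function $u+2g/u$ is strictly decreasing for $0<u\leq d-2$, and at $u=d-2$ the denominator equals $d(d-1)$. Both assertions follow.
\end{proof}

Let $r$ be the sum, over all closed fibers, of the number of irreducible components minus one. The following is well known; compare \cite{SB,Gu}.

\begin{lemma}\label{Euler number}
If $F$ is rational, then $c_2(S)=-2w+b_2(S)-2\geq -2w+r$.
\end{lemma}

\begin{proof}
The Albanese map contracts the fibers and hence factors over $C$. So $b_1(S)=b_3(S)=2b$, and $c_2(S)=2-4b+b_2(S)$. The vertical curves and an ample class span a subgroup of rank $2+r$ in the N\'eron--Severi group, whence $b_2(S)\geq 2+r$.
\end{proof}

\section{The curves of cusps}\label{Curves of cusps}

Let $f\colon S\ra C$ be a fibration and $x\in F$ a cusp of type $(e,\beta)$. We retain the notation $x_i,F_i,E_i,m_i,n$ from the preceding section, and write $\Gamma=\Gamma_x$. Curves of cusps have been studied for particular kinds of singularities by Takeda \cite{Takeda} and Shimada \cite{Shimada}. The estimate below needs no assumption on the cusp or on its degenerations in closed fibers.

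\begin{proposition}\label{cusp inequality}
We have
$$
K_S\cdot\Gamma\geq\left(\frac1e+\frac1\beta\right)f^*K_C\cdot\Gamma.
$$
If $\beta\equiv 1$ modulo $e$, then equality holds if and only if every closed point of $\Gamma$ is a cusp of type $(e,\beta)$ on its fiber.
\end{proposition}

\begin{proof}
The point $x$ embeds $k(\Gamma)$ into $\Omega$. Choose a finite extension of $k(\Gamma)$ inside $\Omega$ over which $x_0,\ldots,x_{n+1}$ are defined, and let $B$ be the corresponding smooth projective curve. Write $u\colon B\ra\Gamma\subset S$ for the resulting morphism. Put
$$
T_0=S\times B\quadand Z_0=S\times_CB\subset T_0,
$$
and let $\sigma_0\colon B\ra T_0$ be the graph of $u$. The geometric generic fiber of $(T_0,Z_0,\sigma_0)$ over $B$ is $(S_\Omega,F,x)$.

For $0\leq i\leq n$, let $T_{i+1}$ be the blowing-up of $T_i$ along the section $\sigma_i$, with exceptional divisor $\shE_{i+1}$. It is smooth over $B$, and its formation commutes with passage to fibers. Let $\sigma_{i+1}$ be the section determined by $x_{i+1}$, and $Z_{i+1}$ the strict transform of $Z_i$. The latter is the pullback of $Z_i$ minus $m_i\shE_{i+1}$.

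Write $\shI_i$ for the ideal of $\sigma_i(B)$, and $\shV_i=\shI_i/\shI_i^2=\sigma_i^*\Omega^1_{T_i/B}$. Then $\shE_{i+1}=\PP(\shV_i)$, and its section $\sigma_{i+1}$ corresponds to an exact sequence
$$
0\lra\shL_i\lra\shV_i\lra\shN_i\lra 0
$$
with invertible outer terms. Here $\shN_i=\sigma_{i+1}^*\O(-\shE_{i+1})$, and $\shL_i$ is generically spanned by the equation of the tangent line of $F_i$. The conormal sequence for $\shE_{i+1}\subset T_{i+1}$, pulled back along $\sigma_{i+1}$, reads
\begin{equation}\label{conormal}
0\lra\shN_i\lra\shV_{i+1}\lra\shL_i\otimes\shN_i^{\otimes-1}\lra 0.
\end{equation}
Put $l_i=\deg\shL_i$, $\nu_i=\deg\shN_i$ and $z_i=\deg\sigma_i^*\O(-Z_i)$. For $0\leq i\leq n-1$, we obtain
\begin{equation}\label{recursion}
l_i=l_{i+1}+\nu_{i+1}\quadand z_i=z_{i+1}+e\nu_i.
\end{equation}

We now produce two series of non-zero maps between invertible sheaves. First, the ideal $\O(-Z_i)$ is contained in $\shI_i^{m_i}$. Indeed, this holds over the generic point of $B$, and $\O_{T_i}/\shI_i^{m_i}$ is flat over $B$. Taking leading forms gives a non-zero map $\sigma_i^*\O(-Z_i)\ra\Sym^{m_i}\shV_i$. Generically it lands in the subbundle $\shL_i^{\otimes m_i}$, hence it does so everywhere. We thus have non-zero maps
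$$
\phi_i\colon\sigma_i^*\O(-Z_i)\lra\shL_i^{\otimes m_i}\qquad(0\leq i\leq n).
$$
Second, the subbundle $\shN_{i-1}\subset\shV_i$ from \eqref{conormal} is generically spanned by the equation of the tangent line of $E_i$. By \eqref{transversality}, the composite maps
$$
\psi_i\colon\shN_{i-1}\lra\shV_i\lra\shN_i\qquad(1\leq i\leq n-1)
$$
are non-zero, whereas $\shN_{n-1}=\shL_n$ as subbundles of $\shV_n$. Summing up,
\begin{equation}\label{degree inequalities}
z_i\leq m_il_i\quadand\nu_0\leq\nu_1\leq\ldots\leq\nu_{n-1}=l_n.
\end{equation}

From \eqref{recursion} we get $\deg\shV_0=l_{n-1}+\nu_0+\ldots+\nu_{n-1}$. Using \eqref{recursion} and \eqref{degree inequalities}, we bound $z_0$ in two ways:
\begin{align*}
z_0&=z_{n-1}+e(\nu_0+\ldots+\nu_{n-2})\leq e(\deg\shV_0-\nu_{n-1}),\\
z_0&=z_n+e(\nu_0+\ldots+\nu_{n-1})\leq(m_n+ne)\nu_{n-1}=\beta\nu_{n-1}.
\end{align*}
Hence $(1/e+1/\beta)z_0\leq\deg\shV_0$. Now $\shV_0=u^*\Omega^1_S$. Furthermore, $Z_0$ is the preimage of the diagonal under $S\times B\ra C\times C$, so $\sigma_0^*\O(-Z_0)=u^*f^*\omega_C$. Dividing by the degree of $B\ra\Gamma$ gives the desired inequality.

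We claim that equality holds if and only if all $\phi_i$ and $\psi_i$ are bijective. The condition is clearly sufficient. Conversely, equality forces $\nu_0=\ldots=\nu_{n-1}$, together with $z_i=m_il_i$ for $i=n-1$ and $i=n$. Then \eqref{recursion} gives $z_i-el_i=z_{i+1}-el_{i+1}$ for $i\leq n-2$, so $z_i=m_il_i$ for all $i$. This proves the claim.

Finally, suppose $m_n=1$, and fix a closed point $t\in B$. The map $\phi_i$ is non-zero at $t$ if and only if the fiber $(Z_i)_t$ has multiplicity exactly $m_i$ at $\sigma_i(t)$. In that case, $(Z_{i+1})_t$ is the strict transform of $(Z_i)_t$, and it meets the new exceptional curve only in $\sigma_{i+1}(t)$. By induction on $i$, all $\phi_i$ are non-zero at $t$ if and only if $\sigma_0(t)\in(Z_0)_t$ is a cusp with multiplicity sequence $e,\ldots,e,1$, where $e$ occurs $n$ times. If so, \eqref{transversality} for this cusp shows that the $\psi_i$ are non-zero at $t$ as well. Since $(Z_0)_t$ is the fiber of $f$ through $u(t)$, the second assertion follows.
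\end{proof}

\section{Divisors on ruled surfaces}\label{Ruled}

In this section, $Y\ra B$ is a fibration of genus zero, with fiber class $\Phi$. Contracting vertical $(-1)$-curves one after another, we reach a morphism $\varphi\colon Y\ra P$ onto a $\PP^1$-bundle. Write $E_i$ for the total transforms on $Y$ of the contracted curves. They are effective and satisfy $E_i\cdot E_j=-\delta_{ij}$. There is some freedom in the choice of $\varphi$, which we shall exploit.

\begin{lemma}\label{ruled lemma}
Let $H$ be a $\QQ$-divisor on $Y$ with $H\cdot\Phi=1$, and put $a_i=H\cdot E_i$. Then
$$
K_{Y/B}+2H\equiv(\varphi_*H)^2\,\Phi+\sum(1-2a_i)E_i\quadand(\varphi_*H)^2=H^2+\sum a_i^2.
$$
If $H$ is non-negative on all vertical curves, one can choose $\varphi$ so that $a_i\leq 1/2$ for all $i$.
\end{lemma}

\begin{proof}
Put $H_0=\varphi_*H$. On $P$, the class $K_{P/B}+2H_0$ has fiber degree zero, so it is numerically a multiple of the fiber. From $K_{P/B}^2=0$ one sees that the factor is $H_0^2$. The formulas now follow from $K_{Y/B}=\varphi^*K_{P/B}+\sum E_i$ and $H=\varphi^*H_0-\sum a_iE_i$.

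Each component $E$ of a reducible fiber has $K_Y\cdot E\geq-1$, with equality only for $(-1)$-curves. Since $K_Y\cdot\Phi=-2$, the multiplicities of the $(-1)$-curves in such a fiber add up to at least two. If $H$ is non-negative on vertical curves, one of these $(-1)$-curves therefore has $H\cdot E\leq 1/2$. We contract it. The image of $H$ is again non-negative on vertical curves, and we proceed by induction.
\end{proof}

This will be applied in three ways.

\begin{corollary}\label{ruled corollary}
Let $H$ be a $\QQ$-divisor on $Y$ with $H\cdot\Phi=1$.
\begin{enumerate}
\item If $H$ is non-negative on vertical curves, then $K_{Y/B}+2H\equiv H^2\,\Phi+V$ for some effective vertical $\QQ$-divisor $V$. If $Y$ is a $\PP^1$-bundle, then $V=0$.
\item For any two different sections $D_1$ and $D_2$, the class $K_{Y/B}+D_1+D_2$ is numerically equivalent to an effective vertical $\QQ$-divisor.
\item If $H$ has integral coefficients, then $H\cdot(K_{Y/B}+H)\leq 0$.
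\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take $V=(\sum a_i^2)\Phi+\sum(1-2a_i)E_i$. For (ii), apply the lemma to $(D_1+D_2)/2$. The images $D_1',D_2'\subset P$ are different sections with $(D_1'-D_2')^2=0$, so the coefficient of $\Phi$ is $D_1'\cdot D_2'\geq 0$. For (iii), intersect the first formula of the lemma with $H$. This gives $H\cdot(K_{Y/B}+H)=\sum a_i(1-a_i)$, and the $a_i$ are integers.
\end{proof}

\section{Positivity of the canonical class}\label{Positivity}

Throughout this section, $f\colon S\ra C$ is a relatively minimal fibration with $g\geq 2$ and $b\geq 2$, having threshold $\tau$. Note that $K_S$ is non-negative on vertical curves.

Choose a finite cover $B\ra C$ by a smooth projective curve, say of degree $N$, so that the normalization $\tilde{F}$ of $F$ and its points over the cusps are defined over $k(B)$. The surface $S_B=S\times_CB$ is integral and Gorenstein, and $\omega_{S_B/B}$ is the pullback of $\omega_{S/C}$. Let $Y$ be the minimal resolution of the normalization of $S_B$. Then $Y\ra B$ is a fibration with geometric generic fiber $\tilde{F}$. Write $\Phi$ for its fiber class and $\pi\colon Y\ra S$ for the projection. Each cusp $x\in F$ yields a section $D_x\subset Y$ with $\pi(D_x)=\Gamma_x$.

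Comparing dualizing sheaves, we get
\begin{equation}\label{conductor}
\pi^*K_{S/C}=K_{Y/B}+\Delta,
\end{equation}
where $\Delta$ is an \emph{effective} divisor whose horizontal components are precisely the $D_x$. Indeed, the image of $\Delta$ on the normalization of $S_B$ is the conductor divisor. Moreover, $\Delta\cdot E=-K_Y\cdot E\leq 0$ for each exceptional curve $E$ of the minimal resolution, so $\Delta$ is effective by the negativity lemma.

We shall also use the following classical fact: for a relatively minimal semistable fibration whose generic fiber is smooth of genus at least one, the relative canonical class is nef. In genus at least two, this follows from the nefness of the relative dualizing sheaf of the universal stable curve; see \cite{Szpiro} and \cite[Theorem~0.4]{Keel}. In genus one, it is a consequence of the canonical bundle formula. This fact is not needed when $F$ is rational, which is the only case used in Section~\ref{MY}.

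\begin{theorem}\label{positivity}
The $\QQ$-divisor $A=K_S-\tau f^*K_C$ is nef, and
\begin{equation}\label{main inequality}
K_{S/C}^2\geq-\frac{2g}{2g-1}\,(1-\tau)\gamma w.
\end{equation}
Unless $F$ is rational with exactly one cusp, we even have $K_{S/C}^2\geq-(1-\tau)\gamma w$.
\end{theorem}

\begin{proof}
Let us call a $\QQ$-divisor on $Y$ \emph{admissible} if it is effective and each of its components is vertical or one of the $D_x$. By Proposition~\ref{cusp inequality} and relative minimality, $\pi^*A$ is non-negative on every component of an admissible divisor. Consequently, $A$ is nef as soon as $\pi^*A$ is numerically the sum of a nef and an admissible divisor.

Suppose first that $F$ is not rational, or has at least two cusps. We claim that $\pi^*K_{S/C}$ is numerically the sum of a nef and an admissible divisor. If $F$ is not rational, we enlarge $B$ so that the relatively minimal model $Y_0$ of $Y$ is semistable. Then $K_{Y/B}$ is the pullback of the nef class $K_{Y_0/B}$ plus an effective vertical divisor, and the claim follows from \eqref{conductor}. If $F$ is rational with cusps $x\neq y$, we write
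$$
\pi^*K_{S/C}=(K_{Y/B}+D_x+D_y)+(\Delta-D_x-D_y)
$$
and use Corollary~\ref{ruled corollary}(ii). Now $A=K_{S/C}+(1-\tau)f^*K_C$, and the second summand is nef. So $A$ is nef, and the claim gives
$$
0\leq A\cdot K_{S/C}=K_{S/C}^2+(1-\tau)\gamma w.
$$

It remains to treat the case that $F$ is rational with one cusp. Put $H=\pi^*A/\gamma$ and $\theta=(1-\tau)wN$. Then $H\cdot\Phi=1$ and $\pi^*K_{S/C}\equiv\gamma H-\theta\Phi$. Combining \eqref{conductor} with Corollary~\ref{ruled corollary}(i), we find
\begin{equation}\label{key relation}
2gH\equiv(H^2+\theta)\Phi+V+\Delta.
\end{equation}
The divisor $V+\Delta$ is admissible, so intersecting with $H$ yields
\begin{equation}\label{key estimate}
(2g-1)H^2=\theta+H\cdot(V+\Delta)\geq\theta.
\end{equation}
In particular $H^2+\theta>0$. Thus the right-hand side of \eqref{key relation} is admissible, and $A$ is nef. Since $H^2=NA^2/\gamma^2$, the estimate \eqref{key estimate} means
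$$
K_{S/C}^2+2(1-\tau)\gamma w=A^2\geq\frac{2g-2}{2g-1}\,(1-\tau)\gamma w,
$$
which is \eqref{main inequality}.
\end{proof}

Note that $K_S=A+\tau f^*K_C$ is nef with $K_S^2\geq 2\tau\gamma w>0$, so $S$ is a minimal surface of general type. To describe when equality holds, we use the following terminology.

\begin{definition}
A fibration is \emph{unicuspidal of type $(e,\beta)$} if each of its geometric fibers is an integral rational curve with exactly one singular point, and this point is a cusp of type $(e,\beta)$.
\end{definition}

\begin{proposition}\label{equality}
Suppose that $F$ is rational with exactly one cusp $x$, whose type $(e,\beta)$ satisfies $\beta\equiv 1$ modulo $e$. Then \eqref{main inequality} is an equality if and only if $f$ is unicuspidal of type $(e,\beta)$. In this case, $c_2(S)=-2w$.
\end{proposition}

\begin{proof}
By \eqref{key estimate}, equality means $H\cdot(V+\Delta)=0$. If this holds, then $A\cdot\Gamma_x=0$. By Proposition~\ref{cusp inequality}, each closed fiber has a cusp of type $(e,\beta)$. The component $E$ through this point has multiplicity one in the fiber. By Lemma~\ref{local facts}(ii), the cusp has the same $\delta$ as $x$, namely $\delta=g$. Thus
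$$
2g-2\leq 2p_a(E)-2=K_S\cdot E+E^2\leq 2g-2+E^2.
$$
It follows that $E^2=0$, so $E$ is the whole fiber. Since $\delta=g$, it is rational and has no further singularities.

Conversely, suppose that $f$ is unicuspidal. Each closed point of $\Gamma_x$ is singular on its fiber, so Proposition~\ref{cusp inequality} gives $H\cdot D_x=0$. The morphism $S_B\ra B$ has integral fibers and is smooth at their generic points. Hence the conductor has no vertical component, and the fibers of the normalization of $S_B$ are irreducible and generically reduced. Being Cohen--Macaulay of arithmetic genus zero, they are projective lines. So the normalization is a $\PP^1$-bundle and coincides with $Y$. Therefore $V=0$ and $\Delta$ is a multiple of $D_x$, and equality holds. Finally, $b_2(S)\leq b_2(Y)=2$ because $\pi$ is surjective, and Lemma~\ref{Euler number} gives $c_2(S)=-2w$.
\end{proof}

Eliminating the threshold, we arrive at a bound that involves only the two genera.

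\begin{theorem}\label{Arakelov bound}
Define $d>3$ by $(d-1)(d-2)=2g$. Then
$$
K_S^2\geq\left(1+\frac2d\right)\gamma w=(d+2)(d-3)w.
$$
Equality holds if and only if $f$ is unicuspidal of type $(d-1,d)$, and then $d$ or $d-1$ is a power of $p$.
\end{theorem}

\begin{proof}
Note that $\gamma=d(d-3)$. By Lemma~\ref{threshold bound},
$$
\frac{2g}{2g-1}\,(1-\tau)\leq\frac{2g}{d(d-1)}=1-\frac2d.
$$
The inequality follows from \eqref{main inequality} and $K_S^2=K_{S/C}^2+2\gamma w$. It is an equality precisely when \eqref{main inequality} is one and $F$ has a cusp of type $(d-1,d)$. Such a cusp has $\delta=g$, so $F$ is then rational with exactly one cusp. Now apply Proposition~\ref{equality} and Lemma~\ref{p-power}.
\end{proof}

\section{Fibrations of genus two}\label{Genus two}

In characteristic three we need to know that certain fibrations have many reducible fibers. This comes from the following upper bound for $K_S^2$, in which $r$ is the number introduced before Lemma~\ref{Euler number}. Over the complex numbers, results of this kind go back to Horikawa \cite{Horikawa}. We give a direct proof that allows the geometric generic fiber to be singular.

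\begin{proposition}\label{genus two}
Suppose $p\neq 2$. For every relatively minimal fibration $f\colon S\ra C$ with $g=2$, we have
$$
K_S^2\leq 2\chi(\O_S)+3w+r.
$$
\end{proposition}

\begin{proof}
The canonical pencil maps the generic fiber onto the projective line with degree at most two. The degree is not one, because the generic fiber is regular of genus two. As $p\neq 2$, we get an involution $\iota$, which extends to $S$ by the uniqueness of relatively minimal models. Its fixed scheme is the disjoint union of a smooth curve and some number $\epsilon\geq 0$ of isolated points. Let $\tilde{S}$ be the blowing-up of these points. Then $W=\tilde{S}/\iota$ is smooth, and $W\ra C$ is a fibration of genus zero, say with fiber class $\Phi$. The double cover $\tilde{S}\ra W$ is branched along a smooth curve $R\sim 2L$, with $L\cdot\Phi=3$. The exceptional curves map to vertical connected components $R_1,\ldots,R_\epsilon$ of $R$, which are $(-2)$-curves.

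Put $M=K_{W/C}+L$. Then $M\cdot\Phi=1$ and $M\cdot R_j=-1$. The formulas for double covers give
\begin{gather*}
K_S^2-\epsilon=2(K_W+L)^2=2M^2+4w,\\
2\chi(\O_S)=4\chi(\O_W)+L\cdot(K_W+L)=L\cdot M+w.
\end{gather*}
With Corollary~\ref{ruled corollary}(iii), we infer
$$
K_S^2-2\chi(\O_S)-3w=\epsilon+M\cdot(K_{W/C}+M)\leq\epsilon.
$$

It remains to show $\epsilon\leq r$, which we do fiber by fiber. Let $\Phi$ now denote a particular fiber of $W$, having $m$ components, of which $s$ are among the $R_j$. Let $\Lambda$ be the free abelian group on the components. It has a basis consisting of $\Phi$ and the $m-1$ divisors $E_i$ of Section~\ref{Ruled} that lie in this fiber. So the intersection form induces a non-degenerate pairing on the vector space $\bar{\Lambda}=\Lambda/(2\Lambda+\ZZ\Phi)$ of dimension $m-1$. The $R_j$ in our fiber span a totally isotropic subspace.

We claim that they are linearly independent in $\bar{\Lambda}$. Otherwise $\sum_{j\in J}R_j=\Phi+2G$ for some non-empty set $J$ and some $G\in\Lambda$, because the sum is not divisible by two in $\Lambda$. Taking squares gives $-2|J|=4G^2$, so $|J|$ is even. Intersecting with $M$ gives $-|J|=1+2M\cdot G$, so $|J|$ is odd. This contradiction proves the claim, and $2s\leq m-1$ follows.

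The corresponding fiber of $\tilde{S}$ has at least $m$ components. Hence that of $S$ has at least $m-s\geq s+1$ components. Summing over all fibers yields $\epsilon\leq r$.
\end{proof}

\section{The Miyaoka--Yau inequality}\label{MY}

Let $S$ be a minimal surface of general type, and write $\chi=\chi(\O_S)$. If $c_2(S)\geq 0$, Noether's formula $12\chi=K_S^2+c_2(S)$ gives $K_S^2\leq 12\chi$. For the remaining surfaces we use, as in \cite{Gu,GSZ}, the following result of Shepherd-Barron (see \cite[Theorem~6]{SB}, and also \cite[Section~3]{GSZ}): \emph{if $c_2(S)<0$, the Albanese map induces a fibration $f\colon S\ra C$ with $g\geq 2$ and $b\geq 2$ whose geometric generic fiber $F$ is rational.}

In this situation, Lemma~\ref{Euler number} gives
\begin{equation}\label{Noether}
12\chi\geq K_S^2-2w+r.
\end{equation}
So for each real number $\lambda>2$, we have the implication
\begin{equation}\label{implication}
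K_S^2\geq\lambda w\quad\Longrightarrow\quad K_S^2\leq\frac{12\lambda}{\lambda-2}\,\chi,
\end{equation}
and a strict inequality on the left gives a strict inequality on the right. Together with Theorem~\ref{Arakelov bound} and Proposition~\ref{equality}, this proves a bound for each fiber genus.

\begin{corollary}\label{fixed genus}
Suppose $c_2(S)<0$, and write the genus of the Albanese fibration as $g=(d-1)(d-2)/2$ with $d>3$. Then
$$
K_S^2\leq\frac{12(d+2)(d-3)}{d^2-d-8}\,\chi,
$$
with equality if and only if the fibration is unicuspidal of type $(d-1,d)$.
\end{corollary}

For $g=3$ this recovers the bound $K_S^2\leq 18\chi$ from \cite{GSZ}. We now come to the bound for each characteristic, with the constants $\mu_p$ from the introduction.

\begin{theorem}\label{main}
Every minimal surface $S$ of general type over $k$ satisfies $K_S^2\leq\mu_p\,\chi(\O_S)$. For $p\neq 3$, equality holds if and only if $S$ admits a unicuspidal fibration of type $(2,\max(p,5))$ over a curve of genus at least two.
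\end{theorem}

\begin{proof}
We start with a computation. Consider a relatively minimal fibration with $b\geq 2$ for which $F$ is rational with exactly one cusp, of type $(2,q)$ with $q\geq 5$. Then $2g=q-1$ and $1-\tau=(q-2)/2q$. So \eqref{main inequality} becomes
\begin{equation}\label{double point}
K_S^2\geq\lambda_qw,\qquad\text{where}\quad\lambda_q=(q-3)\left(2-\frac{q-1}{2q}\right)=\frac{(3q+1)(q-3)}{2q}.
\end{equation}
For $p\neq 3$ and $q=\max(p,5)$, we have $12\lambda_q/(\lambda_q-2)=\mu_p$. If the fibration is unicuspidal of this type, Proposition~\ref{equality} gives $K_S^2=\lambda_qw$ and $c_2(S)=-2w$, and thus $K_S^2=\mu_p\chi$.

Now let $S$ be arbitrary. Since $\mu_p>12$, the asserted inequality holds strictly if $c_2(S)\geq 0$. So we assume $c_2(S)<0$ and consider the Albanese fibration. As $F$ is rational, $g$ is the sum of the invariants $\delta$ of its cusps.

\smallskip
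\emph{The case $p\geq 5$.} If $g\geq p-1$, Theorem~\ref{Arakelov bound} gives
$$
K_S^2>\gamma w\geq(2p-4)w>\lambda_pw,
$$
because $\lambda_p<3p/2-4$. Then $K_S^2<\mu_p\chi$ by \eqref{implication}.

Suppose $g<p-1$. Each cusp has $\beta\geq p$ by Lemma~\ref{p-power}, and hence $2\delta\geq(e-1)(p-1)$ by Lemma~\ref{local facts}. So there is only one cusp, and it has $e=2$. Then $\beta=2g+1<2p$ is a power of $p$, which forces $\beta=p$. Now \eqref{double point} and \eqref{implication} give $K_S^2\leq\mu_p\chi$. If equality holds, it also holds in \eqref{double point}, and $f$ is unicuspidal by Proposition~\ref{equality}.

\smallskip
\emph{The case $p\leq 3$.} If $g\geq 3$, then $d\geq 4$, and Theorem~\ref{Arakelov bound} gives $K_S^2\geq 6w$. Hence $K_S^2\leq 18\chi<\mu_p\chi$.

Suppose $g=2$. By Lemma~\ref{local facts}(ii), the curve $F$ has either one cusp of type $(2,5)$ or two cusps of type $(2,3)$. The first possibility requires $p=2$, by Lemma~\ref{p-power}. We then conclude from \eqref{double point} with $q=5$ as above, including the assertion on equality.

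For two cusps we have $\tau=5/6$ and $\gamma=2$. The last assertion of Theorem~\ref{positivity} gives $K_{S/C}^2\geq-w/3$, that is,
\begin{equation}\label{two cusps}
K_S^2\geq\tfrac{11}{3}\,w.
\end{equation}
Since $11/3>16/5=\lambda_5$, we get $K_S^2<32\chi$, which settles $p=2$. For $p=3$, we use \eqref{Noether} to eliminate $r$ from Proposition~\ref{genus two}, and then apply \eqref{two cusps}:
$$
2K_S^2\leq 14\chi+5w\leq 14\chi+\tfrac{15}{11}K_S^2.
$$
This is equivalent to $K_S^2\leq 22\chi$.
\end{proof}

\section{Extremal surfaces}\label{Extremal}

We finally show that our bounds are attained. The first construction is a version of those of Raynaud \cite{Raynaud}, Takeda \cite{Takeda} and Mukai \cite{Mukai}; related examples appear in \cite[Section~4]{GSZ}. We spell it out in the form needed here.

\begin{proposition}\label{unicuspidal examples}
Let $Q>1$ be a power of $p$, and let $m\geq 2$ be prime to $p$. Then there is a unicuspidal fibration of type $(\min(m,Q),\max(m,Q))$ over a curve of genus at least two.
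\end{proposition}

\begin{proof}
Put $N=mQ\geq 6$, and let $C$ be the smooth plane curve of degree $N$ with affine equation $v^N-v=t^{N-1}$. The form $dt$ has no zeros on the affine part $U$. At the unique point $\infty$ outside $U$, the function $s=v/t$ is a uniformizer, and $t$ has a pole of order $N$. The equation can be rewritten as $t=s^{-N}+s^{1-N}t^{2-N}$, so
$$
t=s^{-N}+s^{N(N-3)}t'
$$
for some uniformizer $t'$ at $\infty$. Choose an open neighborhood $U'$ of $\infty$ on which $s$ and $t'$ are regular, $dt'$ has no zeros, and $s$ vanishes only at $\infty$. Inside the weighted projective planes $\PP(m,Q,1)$ over $U$ and $U'$, consider the families of curves
$$
y^m=x^Q+tz^N\quadand y'^m=x'^Q+t'z^N.
$$
The substitutions $x=s^{m(N-3)}x'-s^{-m}z^m$ and $y=s^{Q(N-3)}y'$ glue them to a proper flat family $f\colon S\ra C$.

Where $z\neq 0$, the surface $S$ is smooth because $dt$ and $dt'$ have no zeros. The locus $z=0$ is a section contained in the smooth chart $xy\neq 0$, and $f$ is smooth along it. So $S$ is a smooth proper surface, hence projective. A translation of $x$ identifies each geometric fiber with the curve $y^m=x^Q$. This is integral and rational, and its only singularity is a cusp of the stated type.
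\end{proof}

Note that for $(m,Q)=(p-1,p)$, the generic fiber is a regular twisted form of the curve $X_{p,1}$ from \cite{HS}. In characteristic three, the extremal surface has a different shape.

\begin{proposition}\label{characteristic three}
For $p=3$, there is a minimal surface of general type with $K_S^2=22$ and $\chi(\O_S)=1$. It has a fibration with $g=2$ and $b=4$.
\end{proposition}

\begin{proof}
Let $C$ be the smooth projective curve defined by
$$
v^3-v=h^2+h^{-2}.
$$
This Artin--Schreier cover of the $h$-line is ramified only at the two points $a$ and $a'$ over $h=0$ and $h=\infty$, where the different has exponent six. Hence
$$
\divisor(h)=3a-3a'\quadand\divisor(dh/h)=3a+3a'.
$$
In particular $b=4$. Choose uniformizers $s$ at $a$ and $s'$ at $a'$. Let $P\ra C$ be the $\PP^1$-bundle whose fiber coordinate is $x$ away from $a$ and $a'$, is $x/s$ near $a$, and is $xs'$ near $a'$. It is the projective completion of a line bundle of degree zero. So the section $D$ given by $x=\infty$ has $D^2=0$, and $K_P\equiv-2D+6\Phi$, where $\Phi$ is the fiber class.

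Let $\Gamma_\pm\subset P$ be the horizontal curves defined by $x^3=\pm h$. Then
$$
\divisor(x^3\mp h)=\Gamma_\pm-3D+3\Phi_a-3\Phi_{a'}.
$$
Since $a+a'$ has even degree, its class is divisible by two. Therefore
$$
R=\Gamma_++\Gamma_-+\Phi_a+\Phi_{a'}\sim 2L\qquad\text{for some $L\equiv 3D+\Phi$.}
$$
The curves $\Gamma_+$ and $\Gamma_-$ are disjoint. They are smooth away from $\Phi_a$ and $\Phi_{a'}$, because $dh$ has no zeros there.

Near $a$, write $h=s^3u$ with a unit $u$. As $du/u=dh/h$ vanishes to order exactly three, we have $u=u_0^3+s^4u_1$ with units $u_0$ and $u_1$. In the coordinate $\xi=x/s\mp u_0$, the curve $R$ is given near $\Gamma_\pm\cap\Phi_a$ by
$$
s\,(\xi^3\mp s^4u_1)=0.
$$
This is a point of multiplicity four, and after blowing it up, the strict transform of $R$ is smooth along the exceptional curve. The situation over $a'$ is the same. Let $W\ra P$ be the blowing-up of the four singular points of $R$, with exceptional curves $E_1,\ldots,E_4$. The strict transform of $R$ is smooth and linearly equivalent to $2\tilde{L}$, where
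$$
\tilde{L}\equiv 3D+\Phi-2\sum E_i\quadand K_W+\tilde{L}\equiv D+7\Phi-\sum E_i.
$$
The resulting double cover $\tilde{S}\ra W$ is a smooth surface with
$$
K_{\tilde{S}}^2=2(14-4)=20\quadand\chi(\O_{\tilde{S}})=2(1-4)+\tfrac12(22-8)=1.
$$

The strict transforms of $\Phi_a$ and $\Phi_{a'}$ are $(-2)$-curves in the branch locus, so their reduced preimages are $(-1)$-curves. Contracting them, we get a fibration $S\ra C$ of genus two with $K_S^2=22$ and $\chi(\O_S)=1$. The fibers away from $a$ and $a'$ are the integral curves $y^2=x^6-h^2$. Each $E_i$ meets the branch locus in two points, with multiplicities three and one. So the fibers over $a$ and $a'$ consist of two cuspidal curves of arithmetic genus one. Thus the fibration is relatively minimal, and $S$ is minimal of general type.
\end{proof}

\begin{theorem}\label{sharp}
For every $p$, there are minimal surfaces of general type over $k$ with $K_S^2=\mu_p\,\chi(\O_S)$ and arbitrarily large $K_S^2$. Moreover, for every integer $d\geq 4$ such that $d$ or $d-1$ is a power of $p$, equality holds in Theorem~\ref{Arakelov bound} for some fibration with $2g=(d-1)(d-2)$.
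\end{theorem}

\begin{proof}
For $p\geq 5$, apply Proposition~\ref{unicuspidal examples} with $(m,Q)=(2,p)$, and for $p=2$ with $(m,Q)=(5,2)$. The resulting surfaces are minimal of general type, and extremal by Theorem~\ref{main}. For $p=3$, use Proposition~\ref{characteristic three}. Base-change along a connected \'etale cover of $C$ multiplies $K_S^2$ and $\chi(\O_S)$ by the degree, which can be arbitrarily large. For the second assertion, apply Proposition~\ref{unicuspidal examples} with $\{m,Q\}=\{d-1,d\}$.
\end{proof}

For $p\geq 5$, the extremal surfaces with hyperelliptic Albanese fibration are exactly those of Raynaud, by \cite[Section~3]{GSZ}. We leave open whether non-hyperelliptic unicuspidal fibrations of type $(2,p)$ exist for $p\geq 7$. By Theorem~\ref{main}, they would be the only other surfaces on the line $K_S^2=\mu_p\,\chi(\O_S)$.

\end{document}
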